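\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thr}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title{Kodaira dimension of Hurwitz spaces modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hurwitz spaces of covers of the projective line of degree at most five are classically known to be unirational. We prove that in every characteristic $p>k\geq7$ the Hurwitz space of simple covers of degree $k$, with unordered branch points, is of general type once the genus exceeds a bound independent of $p$. The wild singularities caused by permuting the branch points are controlled by counting extensions of local fields. As an application, the $k$-gonal locus is not separably uniruled.
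\end{abstract}

\maketitle

\section{\bf Introduction and Statement of Main Results}

The general cover of $\PP^1$ of degree $k\leq5$ can be written down with free parameters in every genus \cite{AC}. For a fixed degree $k\geq6$, the published parametrizations reach only finitely many genera \cite{G,ST}. In the opposite direction, the theorems of Harris, Mumford and Eisenbud \cite{HM,EH} rule out a parametrization for $g\geq24$, but only in characteristic zero and for $k\geq g/2+1$.

This paper treats the case in which the degree and a positive characteristic are fixed and the genus grows. We work over $\overline{\FF}_p$ with $p>k$, and put $b=2g+2k-2$. Let $X_{g,k}$ be the space of simply branched covers $C\to\PP^1$ of degree $k$ and genus $g$. Fulton \cite{F} proved that it is irreducible, and finite \'etale over the space of reduced divisors of degree $b$ on $\PP^1$. The Hurwitz space is the affine variety
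$$H_{g,k}=X_{g,k}/\PGL_2.$$

We call a rational pluricanonical form on a variety \emph{everywhere regular} if it has no pole along any prime divisor of any normal birational model. A variety is of \emph{general type} if, for some $m$, the quotients of everywhere regular $m$-canonical forms generate its function field. This is the usual notion whenever a smooth projective model exists.

\begin{thr}\label{main1}
For every $k\geq7$ there is a number $g_0(k)$ such that $H_{g,k}$ is of general type over $\overline{\FF}_p$ for all $g\geq g_0(k)$ and all primes $p>k$.
\end{thr}

\begin{rem}
\begin{enumerate}
\item Reduction from characteristic zero could only reach primes that are large in terms of $g$. When $p\leq b$, the group $S_b$ acts wildly on the compactified space of covers with ordered branch points, and the Reid--Tai criterion does not apply. The canonical class of the ordered space over $\mathbb C$ was studied by Farkas and Mullane \cite{FM}.
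\item Our forms come from a relative Bogomolov inequality in the manner of Moriwaki \cite{M}. Bogomolov expressions on Hurwitz spaces were used by Stankova-Frenkel \cite{St} and by Deopurkar and Patel \cite{DP}. The bundles attached to arbitrary representations of $S_k$ were studied by Castryck, Vermeulen and Zhao \cite{CVZ}. The link between wild quotient singularities and mass formulas for local fields is due to Wood and Yasuda \cite{WY}.
\item We prove nothing for $k=6$ or for $p\leq k$, and we do not exclude inseparable parametrizations.
\end{enumerate}
\end{rem}

Theorem \ref{main1} has the following consequence for the locus $M^1_{g,k}\subset M_g$ of $k$-gonal curves, by which we mean the closure of the image of $H_{g,k}$.

\begin{thr}\label{main2}
Let $p>k\geq7$, and let $g$ be large in terms of $k$. Then $M^1_{g,k}$ is of general type. Neither $M^1_{g,k}$ nor $H_{g,k}$ is separably uniruled, and $X_{g,k}$ is not separably unirational.
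\end{thr}

\section{\bf Proofs of main theorems}

Throughout, $p>k\geq7$, so that $p\geq11$. We put $G=S_k$, $X=X_{g,k}$ and $H=H_{g,k}$. We assume that $b$ exceeds a bound depending only on $k$.

Let $\overline H$ be the coarse space of connected admissible $G$-covers with $b$ \emph{ordered} branch points, all with a transposition as monodromy \cite{HM,ACV}. It is normal, projective, $\mathbb Q$-factorial and finite over $\overline M_{0,b}$, and smooth covers are dense in it. For a prime boundary divisor $E$, let $[E]$ be the multiple of $E$ that occurs in the pullback of the boundary of $\overline M_{0,b}$. In a one-parameter family, a node of thickness $\ell$ on the target contributes $\ell$ to the degree of the corresponding $[E]$. We write $\ord_E h$ for the coefficient of $[E]$ in the divisor of a function $h$.

The divisor $E$ divides the branch points into two \emph{sides}, of sizes $i$ and $b-i$. The part of the cover lying over the component that carries a side is its \emph{tail}. A side of size two has \emph{type} $1$, $2$ or $3$ according to the order of the product of its two transpositions. Let $\Delta_j$ be the sum of the $[E]$ having a side of size two and type $j$. The sum of the cotangent classes of $\overline M_{0,b}$ pulls back to the big class
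$$\psi=\sum_E\frac{i(b-i)}{b-1}[E].$$

We need two known results.

\begin{lem}[\cite{BDPP}; see \cite{FL} for arbitrary characteristic]\label{dual}
A $\mathbb Q$-Cartier divisor on a projective variety is pseudo-effective if it has non-negative degree on every curve meeting a given dense open set.
\end{lem}

\begin{lem}[Krasner \cite{K}; see also \cite{Se}]\label{mass}
The field $\FF_Q((t))$ has at most $nQ^{\nu(n,d)}$ totally ramified separable extensions of degree $n$ and discriminant exponent $d$. Here $\nu(n,d)=0$ if $p\nmid n$, and $\nu(n,d)=1+\lfloor(d-n+1)/p\rfloor$ if $p\mid n$. In the second case extensions exist only if $p\nmid d-n+1$. In particular, $\nu(n,d)\leq d/p$ whenever they exist.
\end{lem}

Let $h\neq0$ be a regular function on $H$, and let $m$ be a positive multiple of $2(b-1)$. Denote the branch points by $x_1,\dots,x_b$, and put $f=\prod(x-x_j)$. The form
\begin{equation}\label{form}
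\Omega=h\cdot(\disc f)^{-m/(b-1)}(dx_1\wedge\dots\wedge dx_b)^{m}
\end{equation}
is regular on $X$ and invariant under $\PGL_2$. Dividing it by the $m$-th power of an invariant volume form of $\PGL_2$ gives a rational $m$-canonical form $\omega_{h,m}$ on $H$. For a side $S$ of $E$ of size $i$, put
$$\gamma_S=\frac{i(i-1)}{b-1}-\frac{\ord_Eh}{m}.$$
We call the pair $(h,m)$ \emph{good} if
\begin{gather}
\gamma_S\leq-1,\ 0,\ \tfrac13\quad\text{for sides of size two and type }1,\ 2,\ 3,\label{good1}\\
\gamma_S\leq i-0.49\,\frac{i(b-i)}{b-1}\quad\text{for all sides}.\label{good2}
\end{gather}
We first construct good pairs, and then show that their forms are everywhere regular.

\subsection{Construction of good pairs}

Let $\rho$ be an irreducible representation of $G$ of dimension $N>1$. Let $\chi_2,\chi_{22},\chi_3$ be the values of its ordinary character on $(12)$, $(12)(34)$, $(123)$, divided by $N$. Put
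$$r=\frac{1-\chi_2}{2},\qquad u=\frac{1-\chi_3}{1-\chi_2^2},\qquad u'=\frac{1-\chi_{22}}{1-\chi_2^2}.$$
For a simple cover with Galois closure $\pi:\widetilde C\to\PP^1$, write
$$V_\rho=(\rho\otimes\pi_*\OO_{\widetilde C})^G=\OO(a_1)\oplus\dots\oplus\OO(a_N),\qquad a_1\geq\dots\geq a_N.$$
The mean of the $a_j$ is $\bar a=-rb/2$.

\begin{lem}\label{balanced}
For a general cover, $(a_1-a_N)^2\leq N(b+2k^2)$.
\end{lem}

\begin{proof}
For a subspace $W\subset\rho$, let $\varphi(W)$ be the average over all transpositions $\tau$ of $\dim\operatorname{im}(W\to\rho/\rho^\tau)-r\dim W$. This function is submodular, so there is a largest subspace minimizing it. That subspace is $G$-stable, hence equal to $0$ or $\rho$. Thus $\varphi\geq0$.

Starting from $V_0=\rho\otimes\OO_{\PP^1}$, let $V_n\subset V_{n-1}$ consist of the sections whose value at a new point $z_n$ lies in $\rho^{\tau_n}$. The first $k-1$ transpositions $\tau_n$ are chosen to generate $G$. To choose a later one, write $V_{n-1}=\bigoplus\OO(c_j)$ with decreasing $c_j$, and let $W_j\subset\rho$ be the fibre at $z_n$ of the first $j$ summands. A triangular change of the splitting shows that $V_n\cong\bigoplus\OO(c_j-\epsilon_j)$, where $\epsilon_j\in\{0,1\}$ and
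$$\epsilon_1+\dots+\epsilon_j=\dim\operatorname{im}(W_j\to\rho/\rho^{\tau_n}).$$
Since $\varphi\geq0$, summation by parts gives a $\tau_n$ with $\sum(c_j-\bar c)(\epsilon_j-r)\geq0$. For this choice $\sum(c_j-\bar c)^2$ increases by at most $N$. Hence this sum is at most $N(b/2+k^2)$ for $V_{b/2}$, and $V_{b/2}$ satisfies the asserted bound.

Now attach to each $z_n$ a line with two branch points. Take the trivial $G$-cover of the central line, and over the $n$-th attached line the cover induced from a double cover with group $\langle\tau_n\rangle$. This is a connected admissible cover. On it, the invariant sections of $\rho\otimes\OO(l)$, with $\OO(l)$ pulled back from the central line, form the space $H^0(V_{b/2}(l))$. By semicontinuity, $h^0(V_\rho(l))\leq h^0(V_{b/2}(l))$ for a general cover and all $l$. The two bundles have the same rank and degree, and the lemma follows.
\end{proof}

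\begin{prop}\label{bogomolov}
Let $\varepsilon>0$. If $b$ is large in terms of $k$ and $\varepsilon$, then
$$\left(\tfrac12+\varepsilon\right)\psi-2\Delta_1-(2-u')\Delta_2-\left(2-\tfrac{32}{27}u\right)\Delta_3$$
is big on $\overline H$.
\end{prop}

\begin{proof}
Let $Y\to P\to B$ be a family of admissible $G$-covers over a smooth projective curve, whose general member is smooth and satisfies Lemma \ref{balanced}. We identify divisors on $P$ with their pullbacks, and divide all intersection numbers on $Y$ by $|G|$. Let $\Sigma$ be the sum of the $b$ branch sections, so that $\Sigma^2=-\psi$.

Each component $R$ of the ramification divisor $\Sigma/2$ is fixed by a transposition $\tau$. Let $\EE\subset\rho\otimes\OO_Y$ be the bundle of sections with values in $\rho^\tau$ along each such $R$. On the generic fibre it is the pullback of $V_\rho$. We have $c_1(\EE)=-rN\Sigma/2$ and $\operatorname{ch}_2(\EE)=rN\Sigma^2/8$. With $\beta=c_1^2/N^2-2\operatorname{ch}_2/N$, this gives
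$$\beta(\EE)=\frac{1-\chi_2^2}{16}\,\psi.$$

Let $Z$ be a component of a fibre of $P$ with just one node, of thickness $\ell$, and two branch points. Near a component of its preimage, $\EE$ decomposes as $\rho$ does under the group generated by the two transpositions. We measure degrees on this component per sheet over $Z$. A one-dimensional summand has degree $-w$, where $2w$ is the number of the two transpositions that act on it by $-1$.

In type $3$ there are also two-dimensional summands, of degree $-1$. Here the cover of degree $k$, with its tail blown down, is locally $x=y^3+sy$. The component in question is a conic in the plane of the roots $y_1+y_2+y_3=0$, with six sheets over $Z$. Near it, the vector $(y_1,y_2,y_3)$ spans a line subbundle of the summand, of degree $-1/3$. The quotient has degree $-2/3$.

Thus $\EE$ is filtered near $Z$ with line bundle quotients $L$ of degrees $-w$. We replace each $L$ by $L(-w\ell Z)$; these twists are Cartier on $Y$. For a two-dimensional summand this means twisting by $-\ell Z/3$ and then taking the preimage of a further twist of the quotient. As $(\ell Z)^2=-\ell$, the modification adds $\ell\sum w^2$ to $2\operatorname{ch}_2$ and $\ell(\sum w)^2$ to $c_1^2$. So it lowers $\beta$ by $\ell$ times the variance of the numbers $w$. In the three types the variances are
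$$\frac{1-\chi_2^2}{4},\qquad\frac{1+\chi_{22}}8-\frac{\chi_2^2}4,\qquad\frac{11+16\chi_3}{108}-\frac{\chi_2^2}4.$$
Modifying at every $Z$, we obtain a bundle $\EE'\subset\EE$ with
\begin{equation}\label{beta}
\frac{8\beta(\EE')}{1-\chi_2^2}=\tfrac12\psi-2\Delta_1-(2-u')\Delta_2-\left(2-\tfrac{32}{27}u\right)\Delta_3.
\end{equation}

After blowing up $Y$, the flag of partial sums of $V_\rho=\bigoplus\OO(a_j)$ extends to a flag of subbundles $\mathcal F_j\subset\EE'$. Put $\xi_j=c_1(\mathcal F_j/\mathcal F_{j-1})-c_1(\EE')/N$. Then $N\beta(\EE')=-\sum\xi_j^2$. The class $\xi_j-(a_j-\bar a)\Sigma/b$ has degree zero on a fibre, so the Hodge index theorem gives
$$\xi_j^2\leq\frac{2(a_j-\bar a)}b\,\xi_j\cdot\Sigma+\frac{(a_j-\bar a)^2}{b^2}\,\psi.$$

The bundle $\EE'|_R$ is a subsheaf of $\EE|_R$, whose graded pieces are copies of $\OO_R$ and of the non-negative bundle $\OO_R(-R)$. Also, $\mathcal F_j$ has non-positive degree on exceptional curves. Hence $c_1(\mathcal F_j)\cdot\Sigma\leq j\psi/2$. Moreover $-c_1(\EE')\cdot\Sigma/N\leq2\sum\ell\leq2\psi$. It follows that $(\xi_1+\dots+\xi_j)\cdot\Sigma\leq3N\psi$, and summation by parts yields
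$$\beta(\EE')\geq-(6\eta+\eta^2)\psi,\qquad\eta=(a_1-a_N)/b.$$
By Lemma \ref{balanced}, $\eta\to0$ as $b\to\infty$. We conclude by \eqref{beta}, Lemma \ref{dual} and the bigness of $\psi$.
\end{proof}

\begin{prop}\label{exist}
There is a good pair for which all the inequalities \eqref{good1} and \eqref{good2} are strict.
\end{prop}

\begin{proof}
Squaring the sum of all transpositions in the group algebra gives
$$\binom k2=2(k-2)u+\binom{k-2}2u'.$$
Thus $u'<1$ if and only if $u>u_0:=1+\frac1{2(k-2)}$, and the same holds for convex combinations of pairs $(u,u')$. Since $k\geq7$, we have $u_0<9/8$.

For a partition with two rows, $1-3\chi_2+2\chi_3=0$, so $u=3/(2+2\chi_2)$. The partition $(k-1,1)$ has $u=\frac{3(k-1)}{4(k-2)}<u_0$. The partition $(\lceil k/2\rceil,\lfloor k/2\rfloor)$ has $u=\frac{k-1}{k-2}$ for even $k$ and $u=\frac k{k-1}$ for odd $k$. Both values exceed $u_0$. Hence a rational convex combination has $u'<1$ and $\frac{32}{27}u-1<\frac13$.

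Choose a rational $\mu\in(1,1.01)$ with $\mu(\frac{32}{27}u-1)<\frac13$. Let $\Theta$ be $\mu$ times the corresponding combination of the divisors in Proposition \ref{bogomolov}. It is big and supported on the boundary, so $\operatorname{div}h+m\Theta\geq0$ for some function $h$ and some sufficiently divisible $m$. Replacing $h$ by the product of its conjugates under $S_b$, and $m$ by $b!\,m$, makes $h$ a regular function on $H$.

For the three types, $\ord_E(h)/m$ is at least
$$\mu(1-2\varepsilon),\qquad\mu(1-u'-2\varepsilon),\qquad-\mu\left(\tfrac{32}{27}u-1+2\varepsilon\right).$$
For every $E$ it is at least $-\mu(\frac12+\varepsilon)\frac{i(b-i)}{b-1}$. It remains to take $\varepsilon$ small and then $b$ large.
\end{proof}

We call a tail \emph{polynomial} if each of its components is rational and totally ramified over the node. Tails of types $2$ and $3$ are polynomial.

\begin{lem}\label{small}
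Let $(h,m)$ be good, and let $S$ be a side of size $i\leq b/4$. Then $\gamma_S\leq\frac23(i-1)$. If $i=3$, then $\gamma_S\leq1$, and $\gamma_S\leq0$ unless the tail is polynomial.
\end{lem}

\begin{proof}
For $i=2$ use \eqref{good1}. By \eqref{good2} we have $\gamma_S\leq0.52\,i$ for $5\leq i\leq20$, and $\gamma_S\leq0.6325\,i$ for $20\leq i\leq b/4$. These bounds suffice.

Let $i=3$ or $4$. Configurations of $i$ points on $\mathbb A^1$, up to affine maps, form a space $\PP^{i-2}$. Move $S$ along a general line in this space, keeping the other side fixed and general. The resulting curve in $\overline M_{0,b}$ has degree $-1$ on the divisor of $S$ and degree $1$ on the divisor of each pair in $S$. It meets no other boundary divisor. Lifting it to $E$ and intersecting with $\operatorname{div}h$, we obtain
$$\gamma_S\leq\binom i2\,\bar\gamma.$$
Here $\bar\gamma\leq1/3$ is the average of $\gamma$ over the collisions of pairs, counted with multiplicity. So $\gamma_S\leq1$ for $i=3$, and $\gamma_S\leq2$ for $i=4$.

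Consider a non-polynomial tail with $i=3$. If its components have degree at most two, there are no collisions of type $3$, and $\bar\gamma\leq0$. Otherwise, by the Riemann--Hurwitz formula, its branched component is $x=y^2+wy+s/y$. The discriminant of the three critical values is a constant times $s(w^3-27s)^3$, where $w$ and $s$ have weights $1$ and $3$. Thus a quarter of the collisions have type $1$ and the rest have type $3$. Again $\bar\gamma\leq0$.
\end{proof}

\subsection{An inequality over local fields}

Fix a good pair $(h,m)$ defined over $\FF_Q$. Let $F=\FF_Q((t))$, with ring of integers $O$ and valuation $v(t)=1$. We call $z\in X(F)$ \emph{reduced} if its branch points $x_j$ are integral and no disc $v(x-c)\geq1$ with $c\in\overline{\FF}_p$ contains more than $b/2$ of them.

A \emph{cluster} is a set $S$ of at least two branch points cut out by a disc $v(x-c)\geq s$ with $s>0$. Its depth is the least value of $v(x_i-x_j)$ on $S$. Let $\ell_S$ be its depth minus the depth of the next larger cluster, the latter being taken as $0$ if $S$ is maximal.

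Clusters with $|S|\leq b-2$ are sides of the nodes of the stable limit of $z$, and the $\ell_S$ belonging to a node add up to its thickness. Thus $\gamma_S$ is defined for them. For $i=|S|\geq b-1$ we put $\gamma_S=i(i-1)/(b-1)$, which also satisfies \eqref{good2}. Then
\begin{equation}\label{val}
\frac1m\,v\bigl(h(z)(\disc f)^{-m/(b-1)}\bigr)\geq-\sum_S\gamma_S\ell_S.
\end{equation}

Let $L=F[x]/(f)$, and let $d$ be the discriminant exponent of its maximal order $O_L$. For $\alpha\in L$, let $\alpha_j$ be the conjugate corresponding to $x_j$. Define the order
$$M=\{\alpha\in O_L:\ v(\alpha_i-\alpha_j)\geq v(x_i-x_j)\text{ for all }i,j\}.$$
Over the maximal unramified extension of $F$, the algebra $L$ becomes a product of totally ramified fields $L_j$, of degrees $n_j$ and discriminant exponents $d_j\geq n_j-1$. Put
\begin{gather*}
a=\operatorname{length}(O_L/M)+\frac d2,\qquad\nu=\sum_j\nu(n_j,d_j),\\
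e(z)=a-\nu-\sum_S\gamma_S\ell_S.
\end{gather*}
Over the integers $O'$ of a splitting field, $M\otimes O'$ is a lattice in $O'^{\,b}$ whose determinant has valuation $a$. It lies in the lattice of all vectors satisfying the inequalities that define $M$. Together with Lemma \ref{mass}, this gives
\begin{equation}\label{first}
a\geq\Lambda:=\sum_S(|S|-1)\ell_S,\qquad\nu\leq d/11.
\end{equation}

\begin{prop}\label{local}
If $z$ is reduced and has a cluster, then $e(z)\geq1$.
\end{prop}

\begin{proof}
We may replace $F$ by $\overline{\FF}_p((t))$.

\smallskip
\emph{Case 1: every cluster has at most $b/4$ points.} All the quantities above are sums over the maximal clusters. We first consider one maximal cluster, with $i$ points and $l$ field factors, and use the same letters for its contributions.

The order $M$ lies in $M_0=O+\operatorname{rad}O_L$, which has colength $l-1$ in $O_L$. With $\kappa=\operatorname{length}(M_0/M)$ we get
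$$a=l-1+\kappa+\frac d2\geq\frac{i+l}2-1+\kappa.$$
By the definition of $M$, the number $\Lambda$ can only increase if we compute it from the conjugates of another element of $M$. If $L$ is tame and $\kappa=0$, a general tuple of uniformizers gives
\begin{equation}\label{generic}
\Lambda\leq l-\frac1{\min n_j}\leq l-\frac li.
\end{equation}
By Lemma \ref{small} and \eqref{first}, we always have $e\geq a-\frac23\Lambda-\nu\geq a/3-\nu$.

Suppose that $L$ is wild. Then $\nu\geq1$ and $a\geq11\nu/2$, so $e\geq1$ unless $\nu=1$ and $a=11/2$. In that case $L$ is a field of degree $11$ with $d=11$, and $M=O_L$. The conjugates of a uniformizer differ by elements of valuation $1/10$. Hence $\Lambda\leq1$, and again $e\geq1$.

Suppose that $L$ is tame and $i\geq4$. If $\kappa=0$, then \eqref{generic} gives
$$e\geq\frac i2-1-\frac{l(i-4)}{6i}\geq\frac{i-1}3\geq1.$$
If $\kappa\geq1$, then $a\geq3$ unless $(i,l,\kappa)=(4,1,1)$. In that case $a=5/2$ and $M=O+\varpi^2O_L$, where $\varpi^4=t$. The element $\varpi^2+\varpi^3$ gives $\Lambda\leq2$, so $e\geq1$.

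For $i=3$, Lemma \ref{small} gives $e\geq a-\Lambda/2\geq a/2$. We may therefore assume $a<2$, so that $\kappa=0$ and $l\leq2$. If $l=2$, then $a=3/2$ and $\Lambda\leq1$, whence $e\geq1$. If $l=1$, there is a single cluster $S$, of depth $1/3$, and $e=1-\gamma_S/3$. For $i=2$ we have $e\geq(1-\gamma_S)\ell_S$ with $\ell_S\in\frac12\mathbb Z$.

Thus each maximal cluster contributes at least $1/3$. It contributes at least $1$ unless it is one of the following:
\begin{itemize}
\item a pair of type $2$ and depth $1/2$;
\item a pair of type $3$ and depth at most $1$;
\item a triple of depth $1/3$, with polynomial tail and no smaller cluster.
\end{itemize}

Assume $e(z)<1$. Then there are at most two maximal clusters, and they belong to this list. Their tails are polynomial. Blowing them down, we see that over a finite extension $z$ specializes to a map $C_0\to\PP^1$ with $C_0$ smooth and connected.

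This map has no non-trivial automorphism. Indeed, its automorphism group fixes the ramification point above a simple branch point, and so has order at most two. If the order were two, the quotient cover of degree $k/2$ would be branched only at the clusters. They would then contain at least $2(k-2)\geq10$ branch points, whereas they contain at most six.

The stack of covers is a scheme near a point without automorphisms, so $z$ has smooth reduction already over $O$. Near a ramification point of $C_0$ of index $n\leq4$, the map is
$$x=c+c_1y+c_2y^2+\cdots,$$
with coefficients in $O$, where $c_1,\dots,c_{n-1}\in tO$ and $c_n$ is a unit. Its critical points have $v(y)\geq1/(n-1)$, so its critical values have $v(x-c)\geq n/(n-1)$. Hence each cluster has depth at least $1$, and a pair of type $3$ has depth at least $3/2$. This contradicts the list.

\smallskip
\emph{Case 2: some cluster has more than $b/4$ points.} Call a cluster \emph{large} if it has more than $b/2$ points. The large clusters form a chain, and each is Galois stable. Let $s$ be the depth of the smallest one, or $s=0$ if there is none. We claim that
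\begin{equation}\label{second}
s\leq\frac{2d}b+1,\qquad a\geq\sum_{S\text{ large}}|S|\,\ell_S+0.4\,d-2.
\end{equation}
This is clear if $s=0$. Otherwise choose a factor $L_1$ whose roots lie in the smallest large cluster and for which $d_1/n_1\leq2d/b$.

There is $\theta\in L_1$ of trace $1$ with $v(\theta)\geq-(d_1-n_1+1)/n_1$. For a root $x\in L_1$, the element $c=\operatorname{Tr}(\theta x)\in F$ satisfies $v(x-c)\geq s-(d_1-n_1+1)/n_1$. The right side is less than $1$, because $z$ is reduced. Thus
$$n_1s\leq d_1+1,$$
which proves the first assertion.

Let $s_j$ be the sum of the $\ell_S$ over the large clusters containing the roots of $L_j$. An element of $M$ with zero component in $L_1$ has valuation at least $s_j$ in $L_j$. The projection of $M$ to $L_1$ lies in the order $M_1$ of integers whose conjugates differ by elements of valuation at least $s$. Hence
$$\operatorname{length}(O_L/M)\geq\sum_{S\text{ large}}|S|\,\ell_S-n_1s+\operatorname{length}(O_{L_1}/M_1).$$
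It remains to show that the last length is at least $n_1s-0.1\,d-2$. If $n_1\leq b/20$, this number is negative. Otherwise write $n_1=n'q$, with $q$ a power of $p$ and $p\nmid n'$, and let $\varpi$ be a uniformizer of $L_1$.

If $n'\geq11$, choose a conjugate $\varpi'$ for which $\varpi'/\varpi$ reduces to a primitive $n'$-th root of unity. Then $v(\varpi'^{\,j}-\varpi^j)=j/n_1$ for $n'\nmid j$. So the powers $\varpi^j$ with $n'\nmid j$ and $0<j<n_1s$ are linearly independent modulo $M_1$. There are at least $\frac{10}{11}n_1s-1$ of them, which suffices.

If $n'\leq10$, then $q>b/200$. There are $q-1$ conjugates $\varpi'\neq\varpi$ with $w=v(\varpi'/\varpi-1)>0$, and their values $w$ have sum at most $d_1/n_1$. Choose one with $n_1w\leq d/(q-1)$. Now $v(\varpi'^{\,j}-\varpi^j)=j/n_1+w$ for $p\nmid j$. We obtain at least $\frac{10}{11}n_1s-d/(q-1)-1$ independent powers, which suffices for large $b$. This proves \eqref{second}.

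Add $0.76$ times the bound for $a$ in \eqref{first} to $0.24$ times the bound in \eqref{second}. Using the bounds for $\nu$ and $s$, and $0.096-1/11>0.005$, we find
\begin{equation}\label{mix}
e(z)\geq0.004\,d-2+\sum_Sc_S\ell_S.
\end{equation}
Here $c_S=|S|-\gamma_S$ for large $S$, and $c_S=0.76(|S|-1)-\gamma_S$ otherwise. For $|S|\leq b/2$, inequality \eqref{good2} gives $\gamma_S\leq0.755|S|$. Together with Lemma \ref{small} and \eqref{good2}, this shows that all $c_S\geq0$, and that $c_S\geq b/1000$ when $b/4<|S|\leq0.7\,b$.

If $d\geq b/10$, we are done by \eqref{mix}. Otherwise, fewer than $b/5$ roots lie outside $F$. Let $S$ be a maximal cluster with $|S|>b/4$. At most $b/2$ of its points lie in $F$, since $z$ is reduced. So $|S|\leq0.7\,b$. Also $\ell_S\geq1/\max n_j\geq1/(d+1)$. Therefore
$$e(z)\geq0.004\,d+\frac b{1000(d+1)}-2,$$
which exceeds $1$ for large $b$, uniformly in $d$.
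\end{proof}

\subsection{Regularity of the forms}

\begin{prop}\label{regular}
If $(h,m)$ is good, then $\omega_{h,m}$ is everywhere regular.
\end{prop}

\begin{proof}
We let $Q\to\infty$ through powers of a fixed power of $p$, with $|t|=Q^{-1}$. Implied constants do not depend on $Q$. For a fixed number $C$, let $Z$ be the set of reduced $z\in X(F)$ with $0<v(\disc f)\leq C$. We claim that
\begin{equation}\label{integral}
\int_Z|\Omega|^{1/m}\ll Q^{-1}.
\end{equation}

Divide $Z$ into boundedly many parts, on each of which the pairs $(n_j,d_j)$ and the number $w=\sum\gamma_S\ell_S$ are constant. By Lemma \ref{mass}, a part involves $\ll Q^\nu$ algebras $L$. Each of them has boundedly many possible orders $M$, since the valuations $v(x_i-x_j)$ are bounded and have bounded denominators. The polynomial $f$ is the characteristic polynomial of an element of $M$, and the volume of $M$ for $|dx_1\wedge\dots\wedge dx_b|$ is $Q^{-a}$. Boundedly many covers have a given $f$. By \eqref{val}, each pair $(L,M)$ therefore contributes $\ll Q^{w-a}$. Proposition \ref{local} gives $w-a\leq-1-\nu$, and \eqref{integral} follows.

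Let $D$ be a prime divisor on a normal model $T$ of $H$, and let $n$ be the order of $\omega=\omega_{h,m}$ along $D$. The map $X\to H$ is generically a $\PGL_2$-torsor. As $p\neq2$, every conic splits over the fraction field of the strict henselization at $D$. So we may replace $T$ by a smooth \'etale neighbourhood of the generic point of $D$, on which the torsor has a section outside $D$. After shrinking, we have an \'etale map
$$\Phi:(T\setminus D)\times\PGL_2\to X,$$
and $\Phi^*\Omega$ is the product of $\omega$ and the $m$-th power of an invariant volume form. We may assume that $D$ is smooth and irreducible. We may also assume that $\omega$, and the discriminant of a primitive binary form defining the branch points, have divisors supported on $D$.

Let $U\subset T(O)$ be the set of arcs meeting $D$ transversally. By the Lang--Weil estimate,
$$\int_U|\omega|^{1/m}\gg Q^{-1-n/m}.$$
On $U$ the discriminant has a constant valuation $C$. For each $y\in U$, choose a coordinate on $\PP^1_F$ for which the discriminant of the primitive branch form has least valuation. Then no disc $v(x-c)\geq1$ contains more than $b/2$ roots. Otherwise $c\in\FF_Q$ by uniqueness, and the substitution $x\mapsto c+tx$, followed by division by the content, would lower that valuation.

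Minimality is preserved by $\PGL_2(O)$, and all but a proportion at most $b/Q$ of this group makes the roots integral. So the set of $\sigma\in\PGL_2(F)$ for which $\Phi(y,\sigma)$ is reduced, with $v(\disc f)\leq C$, has measure $\gg1$. Let $Z'$ be the set of all these points $\Phi(y,\sigma)$. Since $\Phi$ has bounded fibres,
$$Q^{-1-n/m}\ll\int_{Z'}|\Omega|^{1/m}.$$

The points of $Z'\setminus Z$ lie in $X(O)$. If $D$ has no centre on the affine variety $H$, there are no such points, once $T$ is small enough. Otherwise their reductions lie over the closure of the centre, which is a proper subvariety. As $\Omega$ is regular on $X$, they contribute $\ll Q^{-1}$. With \eqref{integral} we obtain $Q^{-1-n/m}\ll Q^{-1}$. Hence $n\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $(h,m)$ from Proposition \ref{exist}. Let $h_0=1,h_1,\dots,h_s$ be non-zero regular functions generating the function field of $H$. The inequalities for $(h,m)$ are strict, so all the pairs $(h^nh_j,nm)$ are good when $n$ is large. By Proposition \ref{regular} their forms are everywhere regular, and the quotients of these forms include the $h_j$. None of the lower bounds imposed on $b$ depended on $p$.
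\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
A simple cover $\pi:C\to\PP^1$ has no intermediate cover. For $g>(k-1)^2$, the Castelnuovo--Severi inequality shows that it is the only map of degree $k$ from $C$ to $\PP^1$, up to $\PGL_2$. So $H\to M^1_{g,k}$ is injective, and a general such $C$ has no non-trivial automorphism. At a general point the kernel of the differential is
$$H^0(\pi^*T_{\PP^1})/H^0(T_{\PP^1})=H^0(V_\rho(2)),$$
where $\rho$ is the standard representation. This space vanishes for large $b$ by Lemma \ref{balanced}. Thus $H\to M^1_{g,k}$ is birational, and Theorem \ref{main1} applies to $M^1_{g,k}$.

A non-zero everywhere regular form pulls back to a non-zero everywhere regular form under a dominant, separable and generically finite map. A product with $\PP^1$ has no such form, so $H$ is not separably uniruled. Since $X\to H$ is separable and dominant, $X$ is not separably unirational.
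\end{proof}

\section{\bf Examples}

\subsection{Degrees seven and six}

For $k=7$, the partitions $(6,1)$ and $(4,3)$ have $(u,u')=(\frac9{10},\frac65)$ and $(\frac76,\frac{14}{15})$. The weights $\frac15$ and $\frac45$ give
$$u=\frac{167}{150}<\frac98,\qquad u'=\frac{74}{75}<1,$$
as Proposition \ref{exist} requires. For $k=6$ we have $u_0=9/8$, and no combination of representations satisfies both inequalities.

\subsection{A wild cluster}

Suppose that $p\leq b/4$, and that the only cluster consists of the roots of $x^p+t^nx+t$, where $n\geq1$. It has depth $n/(p-1)$, and
$$M=O_L,\qquad d=pn,\qquad\Lambda=n,\qquad\nu=n.$$
Here the number of wild extensions uses up the whole of the bound $a\geq\Lambda$. The discriminant makes up for this loss: we have $a=pn/2$, and so $e(z)\geq(\frac p2-\frac53)n$.

\end{document}
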